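\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{rmrk}[thrm]{Remark}
\newtheorem{dfn}[thrm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathbf M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fe}{\mathfrak e}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Schoen--Wolfson cones and Lagrangian currents]{Infinitely many Schoen--Wolfson cones minimize area among Lagrangian integral currents}
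\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{\textbf{Introduction}}

A two-dimensional cone which solves the classical oriented Plateau problem is a union of planes. This is no longer so when the competitors in $\C^2$ are required to be Lagrangian, i.e., when the symplectic form $\omega=dx_1\wedge dy_1+dx_2\wedge dy_2$ has to vanish on them. Schoen and Wolfson \cite{SW} showed that the non-flat singularities of Lagrangian minimizing maps are modelled on the cones $\cC_{p,q}$ over the curves
\begin{equation}\label{gamma}
\gamma(\sigma)=\left(\sqrt{\tfrac{q}{p+q}}\ e^{ip\sigma/n},\ \sqrt{\tfrac{p}{p+q}}\ e^{-iq\sigma/n}\right),\qquad n=\sqrt{pq},\quad \sigma\in\R/2\pi n\mathbb Z ,
\end{equation}
where $p\neq q$ are coprime positive integers. They proved that $\cC_{p,q}$ is stable only if $|p-q|=1$. As recorded in \cite{LW}, they also conjectured that the cone with $\{p,q\}=\{1,2\}$ is the only one which minimizes area.

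The meaning of this conjecture depends on the class of competitors. Gaia, Li and Orriols \cite{GLO} have recently proved that all the stable cones minimize among Lagrangian \emph{discs}. For minimization in a homology class, however, or for the Legendrian Plateau problem in the Heisenberg group \cite{O}, one has to compete with surfaces of every genus. In that setting the conjecture has, to our knowledge, remained open: does every $\cC_{p,p+1}$ with $p\geq2$ lose to a surface with handles?

In this paper we show that the answer is no. An integral current in $\C^k$, always understood to have compact support, is called \emph{Lagrangian} if it has dimension $k$ and $\omega$ vanishes on almost all of its tangent planes. We denote the mass by $\M$, and by $\cC^1_{p,q}$ the oriented part of $\cC_{p,q}$ in the unit ball. Our main result is the following.

\begin{thrm}\label{T:main}
There exists $p_0$ with the following property. If $p\geq p_0$, and $T$ is a Lagrangian integral current in $\C^2$ with $\partial T=\partial\cC^1_{p,p+1}$, then
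\[
\M(T)\ \geq\ \pi\sqrt{p(p+1)}\ =\ \M(\cC^1_{p,p+1}),
\]
and equality holds only for $T=\cC^1_{p,p+1}$.
\end{thrm}

\begin{rmrk}
No assumption is made on the topology, regularity or symmetry of $T$, and $T$ need not be exact. Orientability cannot be dropped, see \cite[Proposition 7.8]{SW}. Moreover, the theorem cannot be proved by a single calibration. A calibration would also make the multiples of the cone minimizing, and these are unstable \cite{SW}.
\end{rmrk}

\begin{rmrk}
Together with the instability results of \cite{SW}, Theorem \ref{T:main} decides the minimality among currents of all but finitely many Schoen--Wolfson cones. The constant $p_0$ is effective but large, and we have not computed it. Our proof says nothing about $p<p_0$.
\end{rmrk}

A statement for currents, unlike one for discs, can be combined with slicing. Let $\mathbb H^k=\C^k\times\R$ be the Heisenberg group, with contact form $d\mathsf t-\frac12\sum(x_jdy_j-y_jdx_j)$. An integral $k$-current in $\mathbb H^k$ is \emph{Legendrian} if this form and $\omega$ vanish on almost all of its tangent planes. Its mass is computed with the horizontal metric lifted from $\C^k$.

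\begin{thrm}\label{T:heis}
Let $p\geq p_0$ and $k\geq2$, and let $B$ be the unit ball of $\R^{k-2}\subset\C^{k-2}$. Then $\Sigma=\cC^1_{p,p+1}\times B$ has least mass among the Lagrangian integral currents in $\C^k$ with the same boundary. Likewise, $\Sigma\times\{0\}$ has least mass among the Legendrian integral currents in $\mathbb H^k$ with the same boundary.
\end{thrm}

Orriols \cite{O} proved that the Legendrian Plateau problem has solutions, and that they are regular on a dense open set. By Theorem \ref{T:heis}, in every $\mathbb H^k$ with $k\geq2$ such solutions exhibit infinitely many non-flat types of singularity of codimension two.

We mention some further related work. Wolfson \cite{W} showed that singularities cannot be avoided in certain Lagrangian homology classes. Lee and Wang \cite{LW} resolved each cone with $\min(p,q)>1$ by a Brakke flow, which was regarded as evidence for the conjecture. Stationary surfaces with prescribed conical points are constructed in \cite{GOR}.

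Our starting point is the method used by Danielli, Garofalo and Nhieu \cite{DGN} for the isoperimetric problem in $\mathbb H^k$. One reads off the Lagrange multiplier from an explicit symmetric critical point, and then obtains global minimality and uniqueness from convexity of the unconstrained functional, without any symmetrization. Here the constraint is pointwise, and the multiplier is a logarithmic function. The resulting convexity inequality fails by a term of order $p^{-2}$, as the instability of the multiple covers requires. Two observations make up for this. First, a second multiplier removes the defect over a range of scales of ratio about $e^{\sqrt p/2}$, regardless of the topology of the competitor. Second, where the competitor is close to the cone it has one sheet on average, and this excludes the unstable frequencies. For large $p$ the two regimes overlap, and closeness to a translate of the cone propagates from infinity down to the vertex.

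The quadratic form in the second regime is, up to boundary terms, the second variation computed in \cite{SW}. The selection of a competitor with lower density bounds, and the use of sums over sheets as $BV$ functions, are standard devices, see for instance \cite{AK}. The proofs use only basic facts on integral currents from \cite{Fe}: compactness, slicing, the area formula, the constancy theorem and the isoperimetric inequality.

\section{\textbf{Currents near a Schoen--Wolfson cone}}

From now on $q=p+1$, $\cC=\cC_{p,q}$ and $\cC^1=\cC^1_{p,q}$. We set
\[
\eps=\frac1n,\qquad a=\frac{p+q}{2n},\qquad b=\frac\eps2,\qquad m_1=\frac pn=a-b,\qquad m_2=\frac qn=a+b ,
\]
so that $a^2-b^2=1$. We also set $c_1=\sqrt{q/(p+q)}$ and $c_2=\sqrt{p/(p+q)}$. The letter $C$, and the constants in $O(\cdot)$, are absolute. We write $A\lesssim B$ if $A\leq Cp^CB$. We shall use the parameters
\[
L=\eps^{-1/2},\qquad \eta=\exp(-p^{1/4}),\qquad \delta=\eta^{1/5}.
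\]
Every statement below is for $p$ sufficiently large. Thus any fixed positive power of $\eta$ absorbs the factors implicit in $\lesssim$, and $e^{-L}$ is smaller than any fixed power of $\eta$. In pointwise inequalities a $2$-form stands for its value on a unit simple $2$-vector $\xi$. In integrals with respect to $\|T\|$, $\xi$ is the oriented tangent plane of $T$.

Let $\tau=\gamma'$. Then $(\gamma,\tau)$ is a unitary frame, and $\tau'=-\gamma-i\eps\tau$. Since $|e^{is}-1|\leq|e^{ips}-1|+|e^{iqs}-1|$, distinct strands of $\gamma$ are at distance at least $\eps/C$. Hence
\[
x=(r+iN_1)\gamma(\sigma)+iN_2\tau(\sigma),\qquad |N|<\eps^2r,
\]
defines coordinates on a conical neighborhood $\cU$ of $\cC\setminus\{0\}$, in which $|N|=\dist(x,\cC)$. We write
\[
t=\log r,\qquad \Pi(x)=(t,\sigma),\qquad \vec N=iN_1\gamma+iN_2\tau,\qquad M=rN_2+\tfrac\eps2N_2^2,
\]
and $\cU_k=\cU\cap\{k\leq t\leq k+1\}$. Differentiation gives $dx=(e^1+if^1)\gamma+(e^2+if^2)\tau$, with the orthonormal coframe
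\begin{equation}\label{frame}
e^1=dr,\quad e^2=(r+\eps N_2)d\sigma,\quad f^1=dN_1-N_2d\sigma,\quad f^2=dN_2+N_1d\sigma .
\end{equation}
The tilt of a plane is measured by $E=1-e^1\wedge e^2=\frac12|\xi-\gamma\wedge\tau|^2$.

For $x=(z_1,z_2)$ we let
\[
j_1=\im(\bar z_1dz_1),\qquad j_2=-\im(\bar z_2dz_2),\qquad \vt=j_1-j_2,\qquad \vt'=j_1+j_2,
\]
\[
X=p|z_1|^2,\qquad Y=q|z_2|^2,\qquad h=\frac{X-Y}{X+Y}.
\]
Then $d\vt=2\omega$, and we define $\omega'$ by $d\vt'=2\omega'$. In $\cU$ one has
\begin{equation}\label{z}
z_1=e^{im_1\sigma}(c_1r-c_2N_2+ic_1N_1),\qquad z_2=e^{-im_2\sigma}(c_2r+c_1N_2+ic_2N_1),
\end{equation}
and substitution yields
\begin{equation}\label{tube}
\begin{aligned}
X-Y&=-2nM,\qquad\qquad \omega=dr\wedge dN_1+d\sigma\wedge dM,\\
\vt&=rf^1-N_1e^1-N_2e^2=r\,dN_1-N_1dr-2M\,d\sigma,\\
a\vt'&=(r^2+\eps M)\,d\sigma+b(r\,dN_1-N_1dr)+2S_0,
\end{aligned}
\end{equation}
where $S_0=\frac12(N_1f^2-N_2f^1)$.

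We also need a notion of tilt outside $\cU$. The forms $\mathsf r_i=d|z_i|$ and $\mathsf s_i=j_i/|z_i|$ constitute an orthonormal coframe; where $z_i=0$ we choose the argument of $z_i$ arbitrarily. Put
\[
U^\pm=\mathsf r_1\wedge\mathsf s_2\pm\mathsf r_2\wedge\mathsf s_1,\qquad D^+=1-U^+,\qquad D^-=1-\frac{\omega'+bU^-}{a},
\]
\[
Z_0=D^++D^-+h^2,\qquad Z=Z_0+\frac{\dist(x,\cC)^2}{|x|^2}.
\]
Splitting $\xi$ into its self-dual and anti-self-dual parts, one sees that $(\omega,U^+)$ and $(\omega',U^-)$ are each the first two components of a unit vector of $\R^3$. Therefore
\begin{equation}\label{D}
2D^+\geq\omega^2,\qquad 2D^-\geq(\omega'-1/a)^2+(U^--b/a)^2 .
\end{equation}
Furthermore, $D^++D^-=|\xi-\xi_*|^2$, where $\xi_*$ is dual to $(c_1\mathsf r_1+c_2\mathsf r_2)\wedge(c_2\mathsf s_1+c_1\mathsf s_2)$. The plane $\xi_*$ contains a unit vector within $C|h|$ of $x/|x|$, and on $\cC$ it is the tangent plane. In particular,
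\begin{equation}\label{Z}
C^{-1}Z\ \leq\ E+|N|^2/r^2\ \leq\ CZ\qquad\text{in }\cU.
\end{equation}

\begin{lemma}\label{L:transl}
For $c\in\C^2$ let $\psi_c=\langle c,i\gamma\rangle$. These functions are exactly the real trigonometric polynomials with frequencies $\pm m_1,\pm m_2$, and
\begin{equation}\label{normalpart}
\int(\psi_c^2+\psi_c'^2)\,d\sigma=\pi n|c|^2 .
\end{equation}
For large $r$, the cone $\cC+c$ is a graph $N=N(t,\sigma)$ which converges exponentially, with its derivatives, to $(\psi_c,\psi_c')$ as $t\to\infty$. The part of $\cC+c$ bounded by its slice $\{r=R\}$ has area $\pi nR^2+\Theta(c)+o(1)$ as $R\to\infty$, where
\[
\Theta(c)=\frac12\int(\psi_c^2-\psi_c'^2)\,d\sigma .
\]
\end{lemma}

\begin{proof}[\textbf{Proof}]
The Hermitian products of $c$ with $\gamma$ and with $\tau$ have squares of mean zero. So the real and imaginary parts of each have the same $L^2$ norm, which gives \eqref{normalpart}. The assertions on $\psi_c$ and on the graph are immediate. At the point $s\gamma(\sigma)+c$ one finds
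\[
r=s+\langle c,\gamma\rangle+\frac{\langle c,\tau\rangle^2}{2s}+o(1/s).
\]
Thus $r=R$ means $s^2=R^2-2R\langle c,\gamma\rangle+\langle c,\gamma\rangle^2-\langle c,\tau\rangle^2+o(1)$, and it remains to integrate $s^2/2$ in $\sigma$.
\end{proof}

Suppose that a locally integral cycle $T$ coincides with a translate of $\cC$ near infinity, and that outside a ball it is supported in $\{|N|\leq\eps^3r\}$. By the constancy theorem, $\Pi_\#T$ has multiplicity one there. Since $1=E+(1+\eps N_2/r)\,r\,dr\wedge d\sigma$, in that region we have
\begin{equation}\label{mass}
\|T\|(\{R\leq r\leq 3R\})\ \leq\ CnR^2+2\int_{\{R\leq r\leq3R\}}E\,d\|T\| .
\end{equation}

A Lagrangian current need not have lower density bounds. We obtain them by relaxing the constraint at a controlled price.

\begin{lemma}\label{L:select}
Let $T_0$ be a Lagrangian integral current in the closed unit ball, with $\partial T_0=\partial\cC^1$ and $\M(T_0)\leq\pi n$. There is an integral current $T_1$ in the same ball, with the same boundary, such that $\fm=\M(T_1-T_0)$ satisfies
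\begin{equation}\label{select}
\M(T_1)\leq\pi n-\frac{\fm}2,\qquad \int|\omega|\,d\|T_1\|\leq\fm .
\end{equation}
Moreover, as long as $B(x,s)$ does not meet $\gamma$, the function $f(s)=\|T_1\|(B(x,s))$ satisfies $f\leq\frac32sf'$ a.e., and $f(s)\geq s^2/C$ if $x\in\spt T_1$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
Let $T_1$ minimize $\M(T)+\frac12\M(T-T_0)$ among the integral currents in the closed unit ball with boundary $\partial\cC^1$. Comparison with $T_0$ gives the first inequality in \eqref{select}. The second holds because $T_1\llcorner\omega=(T_1-T_0)\llcorner\omega$.

The nearest point projection onto the ball shows that $T_1$ also minimizes without the restriction on the support. If $S$ has the same boundary as $T_1\llcorner B(x,s)$, we thus have $f\leq\M(S)+\frac12(\M(S)+f)$, that is, $f\leq3\M(S)$. Taking for $S$ the cone over the slice gives $f\leq\frac32sf'$. An isoperimetric filling gives $f\leq Cf'^2$, whence the density bound.
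\end{proof}

\section{\textbf{Minimality of the cones $\cC_{p,p+1}$}}

This section contains the proofs of Theorems \ref{T:main} and \ref{T:heis}. We first construct the multipliers and derive pointwise inequalities. We then study the quadratic form which governs the region near the cone, and transfer its positivity to currents. The proof ends with an iteration over the scales.

Let $X_0=pq/(p+q)$ and $\Lambda=\log(\max(X,Y)/X_0)$. Define $\varsigma=j_1/X$ where $X\geq Y$, and $\varsigma=j_2/Y$ where $X<Y$. In each of these regions $\varsigma$ is closed. The $1$-form
\[
A_0=\frac a2\,\vt'+\frac b2\,(X-Y)\varsigma
\]
is Lipschitz, and we set
\[
\varphi=dA_0-\frac b2\,d\Lambda\wedge\vt .
\]
Up to an exact form, $\varphi$ equals $b\Lambda\omega$, so $b\Lambda$ plays the role of the Lagrange multiplier.

For the second multiplier let $\lambda=\log\frac{X+Y}{2X_0}=2\log|x|+O(\eps)$. Choose smooth functions $\ell(\lambda)$ and $s(\lambda)$, supported in $[-L-1,7/2]$, with
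\[
\ell=\lambda+L+1,\qquad s=1\qquad\text{for }-L\leq\lambda\leq 5/2 .
\]
We require $|s|+|s'|\leq C$ and $|\ell|+|\ell'|\leq CL$. Put
\[
\Xi=d(\ell h^2\vt')+d(sh)\wedge\vt .
\]

\begin{lemma}\label{L:inner}
One has $|\Xi|\leq CL(Z_0+|\omega|)$. Moreover, there is an absolute constant $K$ such that, for $-L\leq\lambda\leq5/2$,
\begin{equation}\label{inner}
1-\varphi+K\eps^2\,\Xi\ \geq\ \eps^2Z_0-C\eps|\omega| .
\end{equation}
\end{lemma}

\begin{proof}[\textbf{Proof}]
The definitions give
\begin{equation}\label{products}
\begin{aligned}
dX\wedge j_1&=X(\omega'+\omega),& dX\wedge j_2&=m_1\sqrt{XY}\,(U^++U^-),\\
dY\wedge j_2&=Y(\omega'-\omega),& dY\wedge j_1&=m_2\sqrt{XY}\,(U^+-U^-).
\end{aligned}
\end{equation}
On both sides of $\{X=Y\}$ we have
\[
d(X-Y)\wedge\varsigma-d\Lambda\wedge\vt=\frac{dX\wedge j_2-dY\wedge j_1}{\max(X,Y)} .
\]
With $k=\sqrt{XY}/\max(X,Y)$, it follows that
\[
\varphi=a\omega'+kb\,(aU^--bU^+).
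\]
In particular, $\varphi$ is bounded, and continuous away from the origin. Using $a^2=1+b^2$ we obtain
\[
1-\varphi=a^2D^-+(1-k)\,b\,(aU^--b)-kb^2D^+ .
\]
Since $0\leq1-k\leq2|h|$, \eqref{D} implies
\begin{equation}\label{defect}
1-\varphi\ \geq\ \tfrac12D^--C\eps^2(h^2+D^+).
\end{equation}

Next let $\varkappa=\sqrt{1-h^2}$, $B=\varkappa(aU^--bU^+)$, and
\[
W=\omega'-\varkappa(aU^+-bU^-)=(1-\varkappa)\omega'+\varkappa a(D^+-D^-).
\]
By \eqref{D} we have $\omega'\geq\frac12-CD^-$, and
\[
|B|\leq C\big(\sqrt{D^-}+\eps D^+\big),\qquad |W|\leq CZ_0,\qquad W\geq C^{-1}(h^2+D^+)-CD^- .
\]
Modulo bounded multiples of $\omega$, \eqref{products} yields
\begin{align*}
d\lambda\wedge\vt'&=2\omega'-W,& dh\wedge\vt'&=-h\omega'+hW+B,\\
d\lambda\wedge\vt&=h\omega'-B,& dh\wedge\vt&=W-h^2\omega'+hB .
\end{align*}
Hence, up to $O(L|\omega|)$,
\[
\Xi=\ell'h^2(2\omega'-W)+2\ell h(hW+B)+s(W-h^2\omega'+hB)+s'h(h\omega'-B).
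\]
This proves the first assertion. For $-L\leq\lambda\leq5/2$ we have $1\leq\ell\leq2L$, and the right-hand side equals
\[
h^2\omega'+\big(1+(2\ell-1)h^2\big)W+(2\ell+1)hB\ \geq\ C^{-1}(h^2+D^+)-CL^2D^- .
\]
Here we used Young's inequality and the smallness of $\eps L$. Since $\eps^2L^2=\eps$, adding $K\eps^2$ times this inequality to \eqref{defect} gives \eqref{inner} for a large fixed $K$.
\end{proof}

At larger scales we replace $\varphi$ by a form adapted to $\cU$, namely
\[
\varphi_o=\Big(r+\frac{\eps M}{r}\Big)dr\wedge d\sigma=e^1\wedge e^2+\frac{\eps^2}2N_2^2\,dt\wedge d\sigma .
\]
In $\cU$ write $\varsigma=\eps\,d\sigma+\tilde\varsigma$ and $\Lambda=2t+\tilde\Lambda$, and let $S_1=-\frac M2\tilde\varsigma-\frac b2\tilde\Lambda\vt$. From \eqref{tube},
\begin{equation}\label{primitive}
A_0-\frac b2\Lambda\vt=\frac{r^2}2d\sigma+\frac b2(r\,dN_1-N_1dr)-bt\,\vt+S_0+S_1 .
\end{equation}
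Differentiating, we find $\varphi=\varphi_o+d(S_0+S_1)+b\tilde\Lambda\omega$.

Let $\zeta(t)$ be equal to $0$ for $t\leq0$, to $3t^2-2t^3$ on $[0,1]$, and to $1$ for $t\geq1$. Note that $\zeta\geq t^2$ on $[0,1]$, and that $0\leq\zeta'\leq6\sqrt\zeta$. On $B(0,3/4)\cup\cU$ we define
\[
A=A_0-\zeta(S_0+S_1)-K\eps^2\ell h^2\vt',\qquad F=-\frac b2\Lambda-K\eps^2sh,\qquad \Phi=dA+dF\wedge\vt,
\]
where the term containing $\zeta$ is zero in the ball. The function $F$ is defined on all of $\C^2\setminus\{0\}$, and $|dF|\leq C\eps/|x|$. We have
\begin{equation}\label{Phi}
\Phi=(1-\zeta)\varphi+\zeta\varphi_o+\zeta b\tilde\Lambda\omega-d\zeta\wedge(S_0+S_1)-K\eps^2\Xi .
\end{equation}

\begin{lemma}\label{L:outer}
There is an absolute constant $C_*$ such that $1-\Phi\geq\mathcal L-C\eps|\omega|$ in $\cU\cap\{t\geq0\}$, where
\[
\mathcal L=wE-\frac{\eps^2}2\zeta N_2^2\,dt\wedge d\sigma+\zeta'\Big(dt\wedge S_0-\eps\frac{N_2^2}{r^2}\Big)-C_*\eps^{3/2}\mathbf 1_{\{t\leq2\}}\frac{|N|^2}{r^2}
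\]
and $w=\zeta\,(1-C_*\eps^{1/2}\mathbf 1_{\{t\leq2\}})+\eps^3(1-\zeta)\geq\eps^3$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
By \eqref{z}, in the two regions $\tilde\varsigma$ equals respectively
\[
\tfrac1p\,d\arg(c_1r-c_2N_2+ic_1N_1)\qquad\text{and}\qquad-\tfrac1q\,d\arg(c_2r+c_1N_2+ic_2N_1),
\]
and $\tilde\Lambda=2m_i|N_2|/r+O(|N|^2/r^2)$ with $i=1,2$. Expand $S_1$ in the coframe \eqref{frame}. In each of its two summands the coefficient of $e^2$ is at most $(\frac\eps2N_2^2+C\eps^2|N|^2)/r$ in absolute value, and those of $f^1,f^2$ are $O(\eps|N|)$. Thus
\[
|dt\wedge S_1|\leq\eps\frac{N_2^2}{r^2}+C\eps^2\frac{|N|^2}{r^2}+C\eps\frac{|N|}r\sqrt E .
\]
After multiplication by $\zeta'$, the last term is at most $C\eps^{1/2}(\zeta E+\eps|N|^2/r^2)$.

Where $t\leq1$ we may use \eqref{inner}, together with the bound $\eps^2Z_0\geq\eps^3E-C\eps^3|N|^2/r^2$, which follows from \eqref{Z}. Finally, $\Xi$ vanishes for $t\geq2$, and $\zeta\eps^2|\Xi|\leq C\eps^{3/2}\zeta(E+|N|^2/r^2+|\omega|)$. Inserting these bounds in \eqref{Phi} proves the lemma.
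\end{proof}

We now turn to the quadratic part of $\mathcal L$. It is convenient to use the normal coordinates $v=(v_1,v_2)=(N_1,M/r)$, in which the constraint is linear:
\begin{equation}\label{linear}
e^{-t}\omega=dt\wedge dv_1+d\sigma\wedge dv_2-v_2\,dt\wedge d\sigma .
\end{equation}
To a function $v(t,\sigma)$ we associate its \emph{jet} $V=(v,g)$, where
\[
g_{11}=\partial_tv_1,\qquad g_{21}=\partial_tv_2,\qquad g_{12}=\partial_\sigma v_1-v_2,\qquad g_{22}=\partial_\sigma v_2+v_1 .
\]
The graph of $v$ is Lagrangian exactly when $g_{12}=g_{21}$. If $|V|/r$ is small, then on the graph $f^i=\sum_j(g_{ij}/r+O(|V|^2/r^2))e^j$. Hence the product of $\mathcal L$ with the area element is
\begin{equation}\label{taylor}
\big(\cQ(V)+O(e^{-t}|V|^3)\big)\,dt\,d\sigma,
\end{equation}
where
\[
\cQ(V)=\frac w2|g|^2-\frac{\eps^2}2\zeta v_2^2+\zeta'\Big(\frac{v_1g_{22}-v_2g_{12}}2-\eps v_2^2\Big)-C_*\eps^{3/2}\mathbf 1_{\{t\leq2\}}|v|^2 .
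\]

We extend $\cQ$ as a Hermitian form, and expand in the orthonormal basis $(2\pi n)^{-1/2}e^{im\sigma}$, $m\in\eps\mathbb Z$. If the $m$-th coefficient of $v$ is $(\alpha,i\beta)$, then that of $(g_{11},g_{21},g_{12},g_{22})$ is $(\alpha',\,i\beta',\,i(m\alpha-\beta),\,\alpha-m\beta)$. We call $\pm m_1,\pm m_2$ the \emph{translation frequencies}. Fix $\chi_0\in C_0^\infty(1,2)$ with $\chi_0\geq0$ and $\int\chi_0=1$, and let
\[
H_m=\int\chi_0\,(\alpha+m\beta)\,dt .
\]

\begin{lemma}\label{L:modes}
Let $m\in\eps\mathbb Z$ and $\alpha,\beta\in H^1_{loc}([0,\infty))$, with $\beta'=m\alpha-\beta$ if $m\neq0$. Assume that $\alpha',\beta'$ decay exponentially, and that $\alpha,\beta$ tend to zero unless $m$ is a translation frequency. Let $V$ be the corresponding jet, and put
\[
Q_m=\int_0^\infty\cQ(V)\,dt-\tfrac12\big(|\alpha(\infty)|^2-|\beta(\infty)|^2\big).
\]
If $m$ is not a translation frequency, then $Q_m\gtrsim\int_0^\infty|V|^2dt$. Otherwise,
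\[
Q_m+C|H_m|^2\ \gtrsim\ \int_0^\infty(|\alpha'|^2+|\beta'|^2)\,dt+|\alpha(1)|^2+|\beta(1)|^2 .
\]
\end{lemma}

\begin{proof}[\textbf{Proof}]
Let $P=\alpha'-\alpha+m\beta$ and $I=\frac12\zeta(|P|^2+|\beta'+m\alpha-\beta|^2)$. We integrate by parts the term $\frac12\zeta'(|\alpha|^2+|\beta|^2-2m\re\bar\alpha\beta)$ of $\cQ$. The contribution at infinity cancels the last term in $Q_m$, and we obtain
\begin{equation}\label{Qm}
Q_m=\int\Big(I-\frac{\eps^2}2\zeta|\beta|^2\Big)+\frac{\eps^3}2\int(1-\zeta)|g|^2-\mathcal E,
\end{equation}
\[
\mathcal E=\eps\int\zeta'|\beta|^2+C_*\eps^{1/2}\int_0^2\Big(\frac\zeta2|g|^2+\eps|v|^2\Big).
\]
For $m\neq0$ we have $mP=\beta''+(m^2-1)\beta$, and a further integration by parts gives
\begin{equation}\label{Km}
\int\Big(I-\frac{\eps^2}2\zeta|\beta|^2\Big)=K_m-\frac{m^2-1}{m^2}\int\zeta'\re(\bar\beta\beta'),
\end{equation}
where
\[
K_m=\frac1{2m^2}\int\zeta\big(|\beta''|^2+2(m^2+1)|\beta'|^2+d_m|\beta|^2\big),
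\]
\[
d_m=(m^2-1)^2-\eps^2m^2=(m^2-m_1^2)(m^2-m_2^2).
\]
The numbers $m_1,m_2$ are consecutive points of $\eps\mathbb Z$. Hence $d_m=0$ at the translation frequencies, and $d_m\geq7\eps^2$ at all the others, since the least of these values of $d_m/\eps^2$ tends to $8$ as $p\to\infty$. We shall repeatedly use Hardy's inequality
\begin{equation}\label{hardy}
\int_0^1|f-f(1)|^2\leq4\int_0^1\zeta|f'|^2 .
\end{equation}
Let $\theta>0$ be a small absolute constant, to be fixed in Case 2.

\emph{Case 1: $|m^2-1|\geq\theta$.} With $I_0=\int I$, we claim that
\begin{equation}\label{far}
\int(\zeta|g|^2+|v|^2)\leq C_\theta I_0 .
\end{equation}
Since $\zeta'\geq0$, for decaying $f$ one has $\int\zeta(|f'|^2+|f|^2)\leq\int\zeta|f'-f|^2$. Together with \eqref{hardy}, this proves \eqref{far} for $m=0$.

If $m\neq0$, then $\int\zeta|\beta'|^2\leq I_0$. Testing $(m^2-1)\beta=mP-\beta''$ against $\chi_0$ gives $|\beta(1)|^2\leq C_\theta I_0$, and so $\int_0^1|\beta|^2\leq C_\theta I_0$. Now \eqref{Km} implies
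\[
(m^2-1)^2\int\zeta|\beta|^2\leq C_\theta(1+m^2)I_0,
\]
and hence $(1+m^2)\int\zeta|\beta|^2\leq C_\theta I_0$. Since $\alpha'-\alpha=P-m\beta$, we control $\alpha$ as for $m=0$, and \eqref{far} follows. For small $\eps$, \eqref{Qm} and \eqref{far} give the conclusion.

\emph{Case 2: $|m^2-1|<\theta$ and $d_m>0$.} Here $(m^2-1)^2\leq2d_m\leq2\theta^2$. Integrating $(|\beta|^2)'$ over $(1,\infty)$ we find, for small $\theta$,
\begin{equation}\label{trace}
K_m\geq(1-C\theta)\sqrt{d_m}\,|\beta(1)|^2\geq\tfrac52\,\eps|\beta(1)|^2 .
\end{equation}
We have $m\alpha=\beta+\beta'$ and $m(\alpha-m\beta)=\beta'+(1-m^2)\beta$. Applying \eqref{hardy} to $\beta$ and $\beta'$, we obtain
\[
\int_0^2\big(|\beta-\beta(1)|^2+|\beta'|^2\big)+\int_0^\infty\zeta|g|^2+\eps\int_0^2|v|^2+\eps^2\int_0^\infty|v|^2\leq CK_m .
\]
It follows that the last term in \eqref{Km} is at most $C\sqrt\theta\,K_m$ in absolute value, and that
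\[
\mathcal E\leq\tfrac54\eps|\beta(1)|^2+C\eps^{1/2}K_m\leq(\tfrac12+C\eps^{1/2})K_m .
\]
For a small fixed $\theta$ we conclude that $Q_m\geq\frac14K_m+\frac{\eps^3}2\int(1-\zeta)|g|^2$, which suffices.

\emph{Case 3: $d_m=0$.} Now $|m^2-1|\leq2\eps$. Since $\alpha+m\beta=(m+1/m)\beta+\beta'/m$, we have $|\beta(1)|^2\leq C(K_m+|H_m|^2)$. The same bound then holds for $|\alpha(1)|^2$ and for $\int_0^2(\zeta|g|^2+|v|^2)$. Thus $\mathcal E$ and the last term in \eqref{Km} are at most $C\eps^{1/2}(K_m+|H_m|^2)$, and the conclusion follows from \eqref{Qm}.
\end{proof}

Our next task is to pass from graphs to currents. Let $\chi(x)=|x|^{-2}\chi_0(\log|x|)$.

\begin{prop}\label{P:outer}
Let $T$ be a locally integral $2$-cycle in $\C^2$ which coincides with $\cC+c_\infty$ outside a compact set, and let $\int|\omega|\,d\|T\|\leq\fm$. Assume that:
\begin{itemize}
\item[(i)] $\spt T\cap\{|x|\geq1/2\}\subset\cU$, and $|N|\lesssim\delta r$ on this set;
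\item[(ii)] $\int_{\cU_k}E\,d\|T\|\lesssim\delta^2e^{2k}$ for $k=0,1,\dots$;
\item[(iii)] $\int\chi(x+c')\,\vec N\,d\|T\|=0$ for some $|c'|\leq\delta$.
\end{itemize}
Then $\mathcal J=\lim_{t_1\to\infty}\int_{\{0\leq t\leq t_1\}}\mathcal L\,d\|T\|-\Theta(c_\infty)$ satisfies
\[
\mathcal J+\frac{\fm}8\ \geq\ \delta\,\sup_{k\geq0}\frac1{1+k}\int_{\cU_k}Z\,d\|T\| .
\]
\end{prop}

\begin{proof}[\textbf{Proof}]
The limit exists by Lemma \ref{L:transl} and \eqref{taylor}, because $d_{m_1}=d_{m_2}=0$. Integrals of $\cQ$ are understood as the same kind of limit, and $\|\cdot\|$ is the $L^2$ norm on the half-cylinder $\{t>0\}$. Put $\varrho=\delta^{1/4}$.

\emph{Step 1: the good set.} Almost every point of the half-cylinder has finitely many preimages in $T$ under $\Pi$, and their signed count is one. Let $G$ be the set of points with a single preimage, of multiplicity one, at which $E\leq\varrho^2$. Let $T_b$ be the part of $T$ over the complement of $G$, and let $\fb=\M(T_b)$. For large $t$ all points belong to $G$.

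Over a point with several sheets, the positively oriented ones are at most twice as many as the negatively oriented ones, and on the latter $E\geq1$. The area formula therefore gives
\[
\varrho^2\|T_b\|(\cU_k)\leq C\int_{\cU_k}E\,d\|T_b\| .
\]
In particular, $\|T_b\|(\cU_k)\lesssim\delta e^{2k}$. Since $\mathcal L\geq\eps^3E-C|N|/r$ and $\delta=\varrho^4$, we also have
\begin{equation}\label{bad}
\int\mathcal L\,d\|T_b\|\gtrsim\varrho^2\fb .
\end{equation}
On $G$ let $V=(v,g)$ be the jet determined by the unique preimage and its tangent plane, and set $V=0$ off $G$. Then $|v|\lesssim\delta e^t$ and $|V|\leq C\varrho e^t$, and \eqref{taylor} applies over $G$.

\emph{Step 2: summing the sheets.} Let $\bar v$ be the signed sum of the coordinates $(v_1,v_2)$ over all preimages. For a test function $\psi(t,\sigma)$ we have $T(d(\psi v_i\,d\sigma))=T(d(\psi v_i\,dt))=0$. This shows that the distributional jet $\bar V=(\bar v,\bar g)$ of $\bar v$ is a measure, and that
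\begin{equation}\label{nu}
\bar V=V+\nu,\qquad |\nu|\leq Ce^{-t}\,\Pi_\#\|T_b\| .
\end{equation}
By \eqref{linear}, $\bar g_{12}-\bar g_{21}=e^{-t}\Pi_\#(T\llcorner\omega)$. Write $\|\nu\|_*=\int e^td|\nu|$ and $\fe=\fb+\fm$. Then
\[
\|\nu\|_*+\|\bar g_{12}-\bar g_{21}\|_*\leq C\fe .
\]
By (i), (ii) and Step 1, the total variations of $\nu$ and $\bar V$ on $\{k\leq t\leq k+1\}$ are $\lesssim\delta e^k$.

\emph{Step 3: low frequencies.} Call $m$ \emph{low} if $|m|\leq p^4$. There are $\lesssim1$ such frequencies. For each of them let $(\alpha,i\beta)$ be the coefficient of $\bar v$. By Step 2, $\alpha$ and $\beta$ are locally $BV$, and $|\alpha|+|\beta|\lesssim\delta e^t$. If $m\neq0$, then
\[
\alpha'=\hat g_{11}+\nu_1,\qquad \beta'=m\alpha-\beta+\nu_2,
\]
where the hat denotes the $m$-th coefficient. The measures $\nu_i$ vanish for large $t$, satisfy $\|\nu_i\|_*\lesssim\fe$, and have variation $\lesssim\delta e^k$ on $[k,k+1]$. Solve
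\[
y'=\mathsf Ay+(\nu_1,\nu_2),\qquad y(0)=0,\qquad \mathsf A=\begin{pmatrix}-3&-1/m\\ m&-1\end{pmatrix}.
\]
If $m=0$, we write instead $\beta'=-i\hat g_{21}+\nu_2$, and take $\mathsf A=-2\,\mathrm{Id}$. In both cases the only eigenvalue of $\mathsf A$ is $-2$, and $|e^{t\mathsf A}|\lesssim(1+t)e^{-2t}$. Therefore
\[
\|y\|_*\lesssim\fe,\qquad |y|\lesssim\delta e^t,\qquad \int|y|^2dt\lesssim\delta\fe .
\]
The pair $(\tilde\alpha,\tilde\beta)=(\alpha,\beta)-y$ satisfies the hypotheses of Lemma \ref{L:modes}, and it has the same limit at infinity as $(\alpha,\beta)$. Let $\tilde v$ be the function with these low coefficients and no others, and let $\tilde V$ be its jet.

Let $\rho$ be the low frequency part of $V-\tilde V$. By construction $\|\rho\|_*\lesssim\fe$. All the coefficients of $\tilde V$ are $\lesssim\delta e^t$, except possibly the $\tilde\alpha'$, and $\tilde\beta'$ for $m=0$. These exceptional components enter $\cQ$ only through their squares, and the corresponding components of $\rho$ are, in modulus, those of $\mathsf Ay$. The bilinear form of $\cQ$ thus satisfies
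\begin{equation}\label{cross}
\Big|\iint\cQ(\tilde V,\rho)\Big|\ \lesssim\ \delta\fe+(\delta\fe)^{1/2}\|\partial_t\tilde v\| .
\end{equation}

\emph{Step 4: the remainder.} Write $V-\tilde V=(v^\sharp,g^\sharp)$. By Lemma \ref{L:transl} this belongs to $L^2$. The low part of $v^\sharp$ is $\lesssim\delta e^t$ and has $*$-norm $\lesssim\fe$, so its squared $L^2$ norm is $\lesssim\delta\fe$.

Let $u$ be the high frequency part of $v_1+iv_2$. Let $\psi$ be the solution of $-(\partial_\sigma+i)\psi=u$ with only high frequencies. Then $|u|+|\psi|\lesssim\delta e^t$ and $\|\psi\|\leq2p^{-4}\|u\|$. We test the identity $(\partial_\sigma+i)(\bar v_1+i\bar v_2)=\bar g_{12}+i\bar g_{22}$ against smooth compactly supported approximations of $\psi$. By \eqref{nu},
\[
\big|\,\|u\|^2-\langle g_{12}+ig_{22},\psi\rangle\big|\lesssim\delta\fe .
\]
The high parts of $g$ and $g^\sharp$ coincide. Hence $\|v^\sharp\|^2-Cp^{-8}\|g^\sharp\|^2\lesssim\delta\fe$. Since $\cQ(V-\tilde V)\geq\frac14\eps^3|g^\sharp|^2-C\eps^{-3}|v^\sharp|^2$, we obtain
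\begin{equation}\label{rem}
\frac{\eps^3}8\|V-\tilde V\|^2-\iint\cQ(V-\tilde V)\ \lesssim\ \delta\fe .
\end{equation}

\emph{Step 5: translations.} Let $v^*$ be the part of $\tilde v$ with translation frequencies. Let $V^*$ be its jet with the two $t$-derivatives replaced by zero, and let $f(t)=\|v^*(t,\cdot)\|_{L^2}$. Define
\[
\cN=\|V-V^*\|^2+\|\partial_tv^*\|^2+f(1)^2 .
\]
By Lemma \ref{L:transl}, the terms at infinity in Lemma \ref{L:modes} add up to $\Theta(c_\infty)$. We sum that lemma over the low frequencies, and use \eqref{cross}, \eqref{rem} and Young's inequality. This gives
\begin{equation}\label{sum}
\iint\cQ(V)-\Theta(c_\infty)\ \geq\ \frac{\cN}{Cp^C}-Cp^C\Big(\delta\fe+\sum|H_m|^2\Big),
\end{equation}
where the sum is over the translation frequencies, and $H_m$ refers to $\tilde v$.

Taking scalar products of (iii) with constant vectors, we see that
\[
\int\chi(x+c')\,(N_1-imN_2)\,e^{-im\sigma}\,d\|T\|=0
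\]
for each translation frequency. Over $G$ we have $\chi(x+c')\,d\|T\|=(\chi_0+O(\varrho))\,dt\,d\sigma$, with support in $\{t\leq3\}$. The contribution of $T_b$ is $\lesssim\delta\min(\delta,\fb)$, and replacing $v$ by $\tilde v$ costs $\lesssim(\delta\fe)^{1/2}$. Thus
\begin{equation}\label{H}
|H_m|^2\lesssim\varrho^2\cN+\delta\fe .
\end{equation}

It remains to estimate the cubic error in \eqref{taylor}. Pointwise,
\[
e^{-t}|V|^3\leq C\varrho|V-V^*|^2+Ce^{-t}|V^*|^3,\qquad |V^*|\lesssim f .
\]
We know that $f\lesssim\delta e^t$ and $|f(t)-f(t')|^2\leq\cN|t-t'|$. Let $t_*=\max\{0,\log(\sqrt{\cN}/\delta)\}$. Whether or not $t_*=0$, we have $f(t_*)\lesssim\sqrt{\cN}$ and $\sqrt{\cN}e^{-t_*}\leq\delta$. Using the first bound on $f$ for $t<t_*$, and the second for $t>t_*$, we get $\int e^{-t}f^3dt\lesssim\delta\cN$. Hence $\iint e^{-t}|V|^3\lesssim\varrho\cN$.

Combining this with \eqref{bad}, \eqref{sum} and \eqref{H}, we conclude that
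\[
\mathcal J+\frac{\fm}8\ \gtrsim\ \cN+\varrho^2\fb .
\]
On the other hand, \eqref{Z} gives $\int_{\cU_k}Z\,d\|T\|\lesssim(1+k)\cN+\fb$. Since $\delta=\varrho^4$, the proposition follows.
\end{proof}

We now fix $T_0$, $T_1$ and $\fm$ as in Lemma \ref{L:select}, and consider the cycle $T=T_1+\cC\llcorner\{|x|>1\}$. For $c\in\C^2$ and $s>0$ let
\[
\mathcal Z(c,s)=\int_{\{s\leq|x-c|\leq2s\}}Z(x-c,\xi)\,d\|T\| .
\]

\begin{dfn}
We say that $T$ is \emph{conical down to the scale} $R\in(0,2]$ if there is $c$ with $|c|\leq\eta^{1/6}$ such that $\mathcal Z(c,s)\leq\eta s^2$ for all $s\geq R$.
\end{dfn}

\begin{prop}\label{P:improve}
If $T$ is conical down to the scale $R$, then $\fm\leq R^2$, and there is $\hat c$ with $|\hat c|\leq\eta^{1/6}$ such that
\begin{equation}\label{improve}
\mathcal Z(\hat c,s)\leq\eta^2R^2\Big(1+\log\frac{2s}R\Big)\qquad\text{for all }s\geq R/2 .
\end{equation}
In particular, $T$ is conical down to the scale $R/2$.
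\end{prop}

\begin{proof}[\textbf{Proof}]
\emph{Step 1: height and mass.} On $\{2\leq|x-c|\leq4\}$ we have $T=\cC$. Thus \eqref{normalpart} and $\mathcal Z(c,2)\leq4\eta$ improve the bound on $c$ to $|c|\lesssim\eta^{1/2}$.

Let $x\in\spt T$ with $|x-c|\geq2R$, and let $d=\dist(x-c,\cC)>0$. If $B(x,d/4)$ meets $\cC\cap\{|\cdot|\geq1\}$, then $d\leq2|c|$ and $|x-c|\geq1/2$. Otherwise the density bound in Lemma \ref{L:select} gives $d^4\leq C\eta|x-c|^4$. In both cases
\begin{equation}\label{height}
\dist(x-c,\cC)\lesssim\eta^{1/4}|x-c| .
\end{equation}
We also have $\|T\|(B(c,s))\lesssim s^2$ for $s\geq R$. If $R\geq1/100$, this follows from $\M(T_1)\leq\pi n$. Otherwise \eqref{mass} bounds the mass of the annuli outside $B(c,3R)$, and the inequality $f\leq\frac32sf'$ of Lemma \ref{L:select} bounds that of $B(c,3R)$.

\emph{Step 2: the new center.} Translate and dilate so that $c=0$ and $R=1/8$, rescaling all currents and $\fm$ accordingly. Minimize
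\[
c'\mapsto\int\chi(x)\dist(x-c',\cC)^2\,d\|T\|
\]
over $|c'|\leq\delta$. By \eqref{height}, the value at $0$ is $\lesssim\eta^{1/2}$. By \eqref{height} and \eqref{normalpart}, and because $\Pi_\#T$ has multiplicity one, the values on $|c'|=\delta$ are $\gtrsim\delta^2=\eta^{2/5}$. So the minimum is attained at an interior point $c'$, where the gradient vanishes.

We move the origin to this point, and call $\hat c$ its position in the original coordinates. Then $|\hat c|\leq\eta^{1/6}$, and hypothesis (iii) of Proposition \ref{P:outer} holds. Hypotheses (i) and (ii) follow from Step 1 and \eqref{Z}. Moreover, by Lemma \ref{L:select} the function $s^{-2/3}\|T\|(B(0,s))$ is nondecreasing for $s\leq1/64$. Hence
\begin{equation}\label{core}
\|T\|(\{\lambda\leq-L\})\lesssim e^{-L/3}.
\end{equation}

\emph{Step 3: the multipliers.} For large $t_1$, let $T'$ be the compact part of $T$ bounded by the smooth loop $\Gamma$ in which $T$ meets $\{t=t_1\}$. The current $T'-(T_1-T_0)$ is Lagrangian and also has boundary $\Gamma$. We apply Stokes' theorem to $A$ on $T'$, and to $F\vt$ on $T'-(T_1-T_0)$. Since $|dF\wedge\vt|\leq C\eps$, we obtain
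\[
T'(\Phi)=\int_\Gamma(A+F\vt)+O(\eps\fm).
\]
To justify this, mollify $A$ and $F$. The bound on $dF\wedge\vt$ is preserved, and the resulting forms converge boundedly to $\Phi$ away from the origin, because $\Phi$ is continuous there.

By \eqref{primitive} and $\int_\Gamma\vt=0$, the integral over $\Gamma$ equals $\pi ne^{2t_1}$. On the other hand, \eqref{select} and Lemma \ref{L:transl} give
\[
\M(T')\leq\pi ne^{2t_1}+\Theta(c_\infty)-\frac{\fm}2+o(1),
\]
where $\cC+c_\infty$ is the original cone in the present coordinates. Subtracting,
\[
\int(1-\Phi)\,d\|T'\|-\Theta(c_\infty)\leq-\frac{\fm}2+C\eps\fm+o(1).
\]
Let $\Omega$ be the part of $\{\lambda>-L\}$ outside $\cU\cap\{t\geq0\}$. We use \eqref{inner} on $\Omega$, Lemma \ref{L:outer} on $\cU\cap\{t\geq0\}$, and \eqref{core} with $|\Phi|\leq C$ on the rest. Letting $t_1\to\infty$, we find
\[
\frac{\fm}4+\eps^2\int_\Omega Z_0\,d\|T\|+\mathcal J\ \lesssim\ e^{-L/3}.
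\]
Proposition \ref{P:outer} now implies
\begin{equation}\label{small}
\fm+\int_\Omega Z_0\,d\|T\|+\sup_{k\geq0}\frac1{1+k}\int_{\cU_k}Z\,d\|T\|\ \leq\ e^{-L/4}.
\end{equation}

\emph{Step 4: the inner annuli.} We still have to estimate $\Psi=\dist(x,\cC)^2/|x|^2$ on $\{1/16\leq|x|\leq3\}$. Choose $\chi_1\in C_0^\infty(1/32,8)$, nondecreasing on $(0,4)$, with $\chi_1'\geq1$ on $[1/16,3]$. Since $T$ is a cycle,
\[
T\Big(d\big(\chi_1(|x|)\,\Psi\,|x|^{-2}\vt'\big)\Big)=0 .
\]
Here we first replace $\Psi$ by nonnegative smooth homogeneous approximations with uniformly bounded gradients on the sphere. The form $\Psi|x|^{-2}\vt'$ is pulled back from the unit sphere, so its differential vanishes on every plane containing $x$. By the properties of $\xi_*$, this differential is $O(\sqrt{Z_0})$ on the support of $\chi_1$, and $|x|^{-1}d|x|\wedge\vt'\geq\frac12-C\sqrt{Z_0}$. Therefore
\[
\int_{\{1/16\leq|x|\leq3\}}\Psi\,d\|T\|\leq C\int_{\{4\leq|x|\leq8\}}\Psi\,d\|T\|+C\int_{\{1/32\leq|x|\leq8\}}\sqrt{Z_0}\,d\|T\| .
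\]
By \eqref{small} and the mass bound of Step 1, the right-hand side is $\lesssim e^{-L/8}$, hence at most $\eta^3$. Returning to the original scale, this and \eqref{small} give \eqref{improve} and $\fm\leq R^2$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T:main}}]
Let $T_0$ be a Lagrangian integral current with $\partial T_0=\partial\cC^1$ and $\M(T_0)\leq\pi n$. We must show that $T_0=\cC^1$. After adding to $T_0$ a large annulus of $\cC$ and rescaling, we may assume that $T_0$ is supported in the closed unit ball.

Define $T_1$, $\fm$ and $T$ as above. Clearly $T$ is conical down to the scale $2$, with $c=0$. By Proposition \ref{P:improve} it is conical down to every scale $R=2^{-j}$. Consequently $\fm=0$, that is, $T_1=T_0$.

Along a subsequence, the centers in \eqref{improve} converge to a point $c$. For each fixed $s$ the right-hand side of \eqref{improve} tends to zero with $R$. Hence $\spt T\subset\cC+c$, and $c=0$ because $T=\cC$ near infinity. The constancy theorem on the connected surface $\cC\setminus\{0\}$ gives $T=\cC$. Thus $T_0=\cC^1$.
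\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T:heis}}]
Let $T$ be a Lagrangian integral current in $\C^2\times\C^{k-2}$ with $\partial T=\partial\Sigma$. Slice it by the map $(\re z_3,\dots,\re z_k)$. On each fiber, $\omega$ is the pull-back of the symplectic form of $\C^2$. For almost every point of $B$, the projection of the slice to $\C^2$ is therefore a Lagrangian integral current with boundary $\partial\cC^1$, up to orientation. By Theorem \ref{T:main} the slice has mass at least $\pi n$. The coarea inequality gives $\M(T)\geq\pi n|B|=\M(\Sigma)$.

The form $\sum(x_jdy_j-y_jdx_j)$ vanishes on $\Sigma$, so $\Sigma\times\{0\}$ is Legendrian and has the same mass as $\Sigma$. The projection $\mathbb H^k\to\C^k$ carries any Legendrian competitor to a Lagrangian one without increasing its mass. The second assertion thus follows from the first.
\end{proof}

\end{document}
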